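\documentclass[12pt]{article}
\usepackage[intlimits]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\red}{/\!\!/}
\newcommand{\db}{\overline{\partial}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Fundamental class in $K$-homology and quantization\\
of singular symplectic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

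\begin{document}

\maketitle
\begin{abstract}
We prove that quantization commutes with reduction at singular values
of the moment map when the singular quotient is quantized by its own
Dirac operator, with no desingularization. The compact connected group
and the invariant compatible almost complex structure are arbitrary.
The Dirac operator of the induced metric on the smooth part of the
quotient is essentially self-adjoint and has discrete spectrum. It
defines a fundamental class in the $K$-homology of the quotient, and
its $L^2$-index is the invariant part of the index on the original
manifold.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected symplectic manifold with a Hamiltonian
action of a compact connected Lie group $G$, moment map $\mu$, and
equivariant prequantum line bundle $L$. An invariant compatible almost
complex structure $J$ gives a Dirac operator $D_M^L$, whose index is a
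virtual representation of $G$. If zero is a regular value of $\mu$,
then $X=\mu^{-1}(0)/G$ is a symplectic orbifold with a Dirac operator
of its own, and the multiplicity of the trivial representation is
\begin{equation}\label{smooth}
 (\ind D_M^L)^G=\ind D_X^L .
\end{equation}
This formula was conjectured by Guillemin and Sternberg~\cite{GS} and
proved by Meinrenken~\cite{Me}; see also~\cite{TZ,Pa}.

If zero is a critical value, then $X$ is a stratified manifold, in
general with nonisolated singularities of large depth, and the
right-hand side of~\eqref{smooth} is not defined a priori. Meinrenken
and Sjamaar~\cite{MS} extended the formula by replacing $X$ with a
partial desingularization $\pi\colon\widetilde X\to X$. In this paper
we show that \eqref{smooth} holds for $X$ itself. Namely, equip the
smooth part $X^\circ$ with the metric and the almost complex structure
inherited from $M$. This metric is incomplete. Nevertheless, for every
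$G$ and every $J$, the Dirac operator on $X^\circ$ is essentially
self-adjoint, has discrete spectrum, and satisfies
\begin{equation}\label{new1}
 (\ind D_M^L)^G=\dim\ker_{L^2}D_X^{L,+}-\dim\ker_{L^2}D_X^{L,-}.
\end{equation}
We deduce this from the result of~\cite{MS} and the identity
\begin{equation}\label{new2}
 [D_X^L]=\pi_*[D_{\widetilde X}^{\widetilde L}]\in K_0(X)
\end{equation}
in integral $K$-homology. The right-hand side of \eqref{new1} involves
only the almost K\"ahler orbifold $X^\circ$ and a line bundle with
connection on it.

The first problem is whether the class $[D_X^L]$ exists at all. For
manifolds with edges, Nazaikinskii, Savin, and Sternin~\cite{NSS}
showed that the Dirac operator on the smooth part gives a class in the
$K$-homology of the singular space only if an obstruction of
Atiyah--Bott type vanishes, and they realized this class by a boundary
value problem; see~\cite{NSS2} for the obstruction on stratified
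manifolds. Boundary conditions can be avoided if the Dirac operators
on the links have a large enough spectral gap~\cite{Ch,BS,HLV,AGR}.
This is usually assumed, or arranged by changing the metric. We have
no such freedom, since the metric is dictated by $M$. Our main
observation (Proposition~\ref{gap}) is that the gap is automatic. The
tangent cones of $X$ are K\"ahler and carry a circle action of period
$2\pi$, and the integrality of its weights gives exactly the required
bound.

Let us mention the closest earlier results. For projective $M$, the
quotient is a variety and can be quantized by sheaf
cohomology~\cite{Sj,Te}. For $G=S^1$, Delarue, Ioos, and
Ramacher~\cite{DIR} expressed the left-hand side of \eqref{new1} in
terms of the geometry of the singular quotient. Boeijink, Landsman,
and van Suijlekom~\cite{BLS} quantized a singular quotient by the
Dirac operator on its principal stratum and proved that this commutes
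with reduction in the example of $T^*G$ with the adjoint action. For
complex varieties with Hermitian metrics induced by an embedding,
analogs of \eqref{new2} were proved for the index in~\cite{PS} and,
in the case of isolated singularities, for the $K$-homology class
in~\cite{BP,Lo}. There one has to choose a closed extension of $\db$,
and one uses the relation $\db^{\,2}=0$, which fails in our setting.
To our knowledge, \eqref{new1} and \eqref{new2} are new.

\section{Geometry}\label{geom}

\paragraph{Singular symplectic quotients.}
Let $G$ be a compact connected Lie group, and let $(M,\omega,\mu)$ be
a Hamiltonian $G$-manifold, not necessarily compact. Set
$$
 Z=\mu^{-1}(0),\qquad X=M\red G=Z/G .
$$
For $z\in Z$, let $H$ be the identity component of the stabilizer
$G_z$. The symplectic slice $V=\ker d_z\mu/\fg z$ splits as
$V^H\oplus W$, where $W^H=0$. Let $Z_W\subset W$ be the zero set of
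the quadratic moment map $\mu_W$ of $H$, and let $\cC=Z_W/H$.

We use the local normal form of Marle, Guillemin, and Sternberg
(see~\cite{SL}). A neighborhood of the orbit $Gz$ is finitely covered
by a neighborhood of the zero section in the Hamiltonian manifold
\begin{equation}\label{model}
 G\times_H(\fh^\circ\times V^H\times W),\quad\text{where}\quad
 Z=G\times_H(\{0\}\times V^H\times Z_W).
\end{equation}
Here $\fh^\circ\subset\fg^*$ is the annihilator of $\fh$. In local
arguments we always pass to this finite cover. Then $X$ becomes the
product of a ball $B\subset V^H$ and a neighborhood of the vertex of
the cone $\cC$. We write $(y,w)$ for points of $B\times W$.

\begin{definition}
The point $z$ is \emph{regular} if $Z_W=\{0\}$, or equivalently, if
the dimension of the stabilizer is constant on $Z$ near $z$. Otherwise
$z$ is \emph{singular}. The sets of regular points are denoted by
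$Z^\circ$, $X^\circ$, $Z_W^\circ$, and $\cC^\circ$.
\end{definition}

The set $X^\circ$ is open and dense and is a symplectic orbifold.
Since $W^H=0$, the points with $w\ne0$ have stabilizers of dimension
less than $\dim H$. Our local arguments go by induction on this
dimension.

Let $\rho$ be the minimum of $1$ and the distance to
$Z\setminus Z^\circ$ in an invariant metric on $M$. This is a positive
Lipschitz function on $X^\circ$. On the cone at a singular point, we
fix an invariant Hermitian metric on $W$, set $r=|w|$, and let $\rho$
be the distance to $Z_W\setminus Z_W^\circ$. This function is
homogeneous of degree one, and $\rho\le r$. The two functions $\rho$
are comparable near $z$.

\paragraph{1. Almost Hermitian structure and the Dirac operator.}
It is convenient to allow slightly more structures than those
compatible with $\omega$.

\begin{definition}
An invariant almost Hermitian structure $(g,J)$ on $M$ is
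\emph{adapted} if its fundamental form $\omega'=g(J\cdot,\cdot)$
satisfies $\iota_{\xi_M}\omega'=\iota_{\xi_M}\omega$ for all
$\xi\in\fg$. An equivariant Hermitian vector bundle $E$ on $M$ is
\emph{admissible} if the identity component of $G_z$ acts trivially on
$E_z$ for every $z\in Z$.
\end{definition}

A prequantum line bundle is admissible, because $\xi\in\fg_z$ acts on
$L_z$ by a multiple of $\langle\mu(z),\xi\rangle$.

Fix an adapted structure. Then $\ker d_z\mu=(J\fg z)^\perp$. Hence for
$z\in Z^\circ$ the horizontal space
$$
 \cH_z=T_zZ^\circ\cap(\fg z)^\perp
 =\bigl((\fg z+J\fg z)^\perp\bigr)^H
$$
is $J$-invariant, and $X^\circ$ inherits an almost Hermitian
structure. The Levi-Civita connection of $X^\circ$ is the orthogonal
projection onto $\cH$ of that of $M$. Thus the covariant derivative of
$J$ on $X^\circ$ is the projection of its covariant derivative on $M$.
In particular, $X^\circ$ is K\"ahler if $M$ is.

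Let $E$ be an admissible bundle with an invariant Hermitian
connection. By a \emph{spinor} on $X^\circ$ we mean an invariant
section of $\Lambda^{0,\bullet}\cH^*\otimes E$ over $Z^\circ$. These
are the sections of an orbifold bundle, graded by the parity of the
degree. The Dirac operator is
$$
 D=D_X^E=\sqrt2\,(\db+\db^{\,*}),
$$
where the adjoint is the formal one. We write $c(\cdot)$ for Clifford
multiplication, $\nabla$ for the Hermitian connection on spinors
induced by projecting the Levi-Civita connection, and $\|\cdot\|$ for
the $L^2$-norm on $X^\circ$. We omit $E$ if it is the trivial line
bundle.

\paragraph{2. Comparison with a product.}
To compare the Dirac operators of two close almost Hermitian
structures $(g,J)$ and $(g_0,J_0)$, we identify the tangent bundles by
the unitary part of the complex linear map $\frac12(1-J_0J)$ and
multiply by the square root of the ratio of the volume forms. This
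gives a unitary identification of the $L^2$ spaces that commutes with
multiplication by functions.

\begin{lemma}\label{compare}
Near a singular point, one can choose the chart $B\times\cC$, an
almost Hermitian structure on $B$, and a trivialization of $E$ so that
\begin{equation}\label{comp1}
 |(D-D_0)u|\le Cr\bigl(|\nabla u|+\rho^{-1}|u|\bigr)
\end{equation}
pointwise, where $D_0$ is the Dirac operator of the product of $B$ and
the K\"ahler orbifold $\cC^\circ$. If $D_t$ corresponds to a smooth
path of adapted structures, then locally on $X$
\begin{equation}\label{comp2}
 |(D_t-D_s)u|\le C|t-s|\bigl(|\nabla u|+\rho^{-1}|u|\bigr).
\end{equation}
In these estimates, one can use for $\nabla$ the connection of any of
the structures involved.
\end{lemma}

\begin{proof}
1. Consider $x\mapsto T_xZ^\circ$ and $x\mapsto\fg x$, in local
coordinates on $M$, as maps of $Z^\circ$ into Grassmannians. We claim
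that their first derivatives are $O(\rho^{-1})$ near every point of
$Z$. The claim does not depend on the coordinates and is obvious near
regular points. In the model \eqref{model}, the two spaces are the
sums of constant spaces with $T_wZ_W^\circ$ and $\fh w$, respectively.
The latter spaces do not change under dilations, so it suffices to
prove the claim in $W$ near the compact set $Z_W\cap\{r=1\}$. There it
holds by induction.

2. Let $\mathfrak m$ be an $H$-invariant complement of $\fh$ in $\fg$.
On the slice $B\times W$, let $\ov\omega$ be the restriction of
$\omega'$, and set
$$
 \ov g(v,v)=\min_{\xi\in\mathfrak m}g(v+\xi_M,v+\xi_M).
$$
These tensors are smooth and $H$-invariant. The fundamental form of
$X^\circ$ is induced by $\ov\omega$, and its metric is the quotient
metric of $(B\times Z_W^\circ,\ov g)$ by $H$.

At the points $(y,0)$, the tensors $\ov g$ and $\ov\omega$ are
compatible, and by $H$-invariance they are block diagonal on
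$V^H\oplus W$. Differentiating the identity
$\iota_{\xi_M}(\omega'-\omega)=0$ for $\xi\in\fh$ at such a point, we
see that $\omega'-\omega$ vanishes on $\fh W$, which spans $W$. So the
$W$-block of $\ov\omega$ is the constant form of $W$. Give $W$ the
Hermitian structure found at $y=0$. There is a smooth family $a(y)$ of
$H$-equivariant linear symplectic maps pulling the $W$-block of
$\ov g(y,0)$ back to that of $\ov g(0,0)$. The diffeomorphism
$(y,w)\mapsto(y,a(y)w)$ commutes with $H$ and preserves $B\times Z_W$.
After this change of chart, $(\ov g,\ov\omega)$ differs by smooth
tensors vanishing at $w=0$ from the product of an almost Hermitian
structure on $B$ and the flat structure on $W$.

3. The reduced metric and form at a point are smooth functions of the
values of $\ov g$ and $\ov\omega$ and of the two subspaces in step~1.
Therefore the difference $\tau$ of the two reduced structures
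satisfies
$$
 |\tau|\le Cr,\qquad |\nabla\tau|\le C(1+r/\rho)\le C'r/\rho .
$$
Since $H$ acts trivially on $E_z$, the bundle $E$ is equivariantly
trivial on \eqref{model} near the zero section. Its connection form is
smooth there, so the induced connection form on $X^\circ$ is bounded.
The principal coefficients of $D-D_0$ are $O(|\tau|)$, and the
zero-order coefficient is $O(1+|\nabla\tau|)$. This gives
\eqref{comp1}. For a path, the same argument gives $|\tau|\le C|t-s|$
and $|\nabla\tau|\le C|t-s|/\rho$, and hence \eqref{comp2}. Finally,
the connections in question differ by $O(\rho^{-1})$.
\end{proof}

\paragraph{3. Partial desingularization.}
Suppose that $Z$ is compact. We recall the construction
of~\cite{MS}, which is the symplectic version of Kirwan's
construction~\cite{Ki}. Stratify $X$ by the connected components of
the sets on which the conjugacy class of $\fg_z$ is constant. Let $S$
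be a closed stratum of singular points. It is a compact symplectic
orbifold. Let $H$ and $W$ correspond to one of its points, and set
$$
 F(W)=(T^*G\times W)\red H=G\times_H(\fh^\circ\times W),\qquad
 K=N_{G\times U(W)}(H)/H ,
$$
where $H$ is embedded diagonally and $N$ denotes the normalizer. The
compact group $K$ acts on $F(W)$ and commutes with $G$.

The normal form near a stratum~\cite{SL,MS} says the following. There
is a principal $K$-orbibundle $P\to S$ with a connection such that a
neighborhood of the preimage of $S$ in $M$ is isomorphic to a
neighborhood $Y$ of $P\times_K(G/H)$ in $P\times_KF(W)$. The group $G$
acts along the fibers, and the symplectic form is given by minimal
coupling. This means that the horizontal and vertical spaces are
symplectically orthogonal, the vertical part is the form of $F(W)$,
and the horizontal part is
\begin{equation}\label{coupling}
 \omega_S+\langle\nu,R_P\rangle .
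\end{equation}
Here $R_P$ is the curvature of $P$, and $\nu$ is, up to sign, the
moment map of $K$ on $F(W)$ that vanishes on $G/H$. We identify $E$
over $Y$ with the pullback of an orbifold bundle $E_S$ on $S$; this is
possible because $E$ is admissible.

Take small numbers $0<\eps<\delta$. In each of the sets
$$
 \{|w|\ge\eps\},\qquad \{|w|\le\delta\},\qquad
 \{\eps\le|w|\le\delta\},
$$
collapse the orbits of the scalar circle action on the boundary. These
symplectic cuts~\cite{Le} will be denoted by $W'$, $\ov W$, and
$\ov W{}'$. They are the blow-up of $W$ at the origin, the projective
space $\mathbb P(W\oplus\mathbb C)$, and the blow-up of the latter at
the origin, with $U(W)$-invariant K\"ahler metrics.

Shrink $M$ to a neighborhood of $Z$ and replace $W$ by $W'$ in $Y$.
This gives a Hamiltonian manifold $M'$ with an admissible bundle $E'$.
Its quotient $X'$ is the \emph{blow-up} of $X$ along $S$. The
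blow-down map $X'\to X$ is defined up to homotopy. The new points of
the zero level have stabilizers of dimension less than $\dim H$. After
finitely many blow-ups one obtains a compact symplectic orbifold
$\widetilde X$, an orbifold bundle $\widetilde E$, and a map
$\pi\colon\widetilde X\to X$.

\begin{theorem}[Meinrenken and Sjamaar~\cite{MS}]\label{ms}
If $M$ is closed and connected and $L$ is an equivariant prequantum
line bundle, then
$(\ind D_M^L)^G=\ind D_{\widetilde X}^{\widetilde L}$.
\end{theorem}

\section{Realization of the Dirac operator}

\paragraph{1. The Dirac operator on the link.}
Let $\cC=W\red H$ be the cone at a singular point, and let $k$ be the
complex dimension of $\cC^\circ$. For $w\in Z_W^\circ$, the vectors
$w$ and $iw$ are tangent to $Z_W^\circ$. Both are orthogonal to the
orbit, the second one because $\mu_W(w)=0$. Hence $\cC^\circ$ is the
metric cone over the link $\Omega=\cC^\circ\cap\{r=1\}$, and the field
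$\kappa=J(r\partial_r)$ generates the action $w\mapsto e^{i\theta}w$.

Trivialize the spinors by parallel transport along the rays and
multiply them by $r^{k-1/2}$. The Dirac operator takes the usual form
on a cone~\cite{Ch},
\begin{equation}\label{cone}
 D_\cC=c\Bigl(\partial_r+\frac Ar\Bigr),\qquad c=c(dr),\quad
 c^*=-c=c^{-1},\quad cA=-Ac ,
\end{equation}
in $L^2((0,\infty),dr;L^2(\Omega))$. Here $A$ is a formally
self-adjoint elliptic operator on $\Omega$. The link is in general
incomplete, so for now we use only compactly supported sections.

\begin{proposition}\label{gap}
For every smooth compactly supported spinor $\phi$ on $\Omega$,
$$
 \|A\phi\|\ge\tfrac12\|\phi\| .
$$
\end{proposition}

\begin{proof}
1. Let $u$ be a compactly supported $(0,\bullet)$-form on a K\"ahler
orbifold. Since $\partial^*u=0$ and the Laplacians of $\partial$ and
$\db$ coincide,
\begin{equation}\label{kahler}
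 \|Du\|^2=2\|\db u\|^2+2\|\db^{\,*}u\|^2=2\|\partial u\|^2 .
\end{equation}
Moreover, $|\partial u|^2=\sum_j|\nabla_{e_j}u|^2$ for a unitary frame
$e_j$ of type $(1,0)$. On the cone, keep only the term with
$e_1=(\partial_r-iJ\partial_r)/\sqrt2$. Set $\ell=-i\nabla_\kappa$. In
the trivialization \eqref{cone}, we obtain
$$
 \Bigl\|\Bigl(\partial_r+\frac Ar\Bigr)v\Bigr\|\ge
 \Bigl\|\Bigl(\partial_r+\frac{\ell-k+\frac12}{r}\Bigr)v\Bigr\| .
$$

2. On a cone, $\nabla(r\partial_r)=1$, and so $\nabla\kappa=J$. It
follows that
$$
 \ell=-i\mathcal L_\kappa+q\quad\text{on $(0,q)$-forms},
$$
where $\mathcal L$ is the Lie derivative. The flow of $\kappa$ has
period $2\pi$. Thus $\ell$ is a self-adjoint operator in $L^2(\Omega)$
with integer spectrum.

Substitute $v=r^{1/2}f(\log r)\phi$, where $f$ is a nonzero real test
function, in the inequality of step~1. The square of the left-hand
side is $\|f'\|^2\|\phi\|^2+\|f\|^2\|(A+\frac12)\phi\|^2$, and the
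right-hand side is computed in the same way. Therefore
\begin{equation}\label{gap1}
 \|(A+\tfrac12)\phi\|\ge\|(\ell-k+1)\phi\| .
\end{equation}

3. The unitary involution $\sigma=e^{i\pi\ell}$ is the product of
$(-1)^q$ and the pullback by $w\mapsto-w$. It anticommutes with
$D_\cC$ and with $c$, and hence commutes with $A$. So it suffices to
consider eigenvectors of $\sigma$.

If $\sigma\phi=(-1)^k\phi$, then $\ell-k+1$ takes only odd values on
$\phi$. By \eqref{gap1}, $\|(A+\frac12)\phi\|\ge\|\phi\|$, and the
assertion follows from the triangle inequality. If
$\sigma\phi=-(-1)^k\phi$, then the previous case applies to $c\phi$,
and $\|Ac\phi\|=\|A\phi\|$.
\end{proof}

\begin{example}
Let $H=S^1$ act on $W=\mathbb C^p\oplus\mathbb C^q$ with weights $1$
and $-1$. The link is $(S^{2p-1}\times S^{2q-1})/S^1$. These are the
fibers of the manifolds with edges that arise from semifree circle
actions. For $p=q=1$, the cone is a plane with angle $\pi$, and the
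constant function gives the eigenvalue $-\frac12$ of $A$. Thus the
bound is sharp. It fails for general K\"ahler cones. On a plane with
cone angle greater than $2\pi$ and holomorphic coordinate $\zeta$, the
function $1/\zeta$ is square integrable near the vertex, and $D$ is
not essentially self-adjoint.
\end{example}

\paragraph{2. Weighted estimate.}
Set
$$
 \|u\|_1=\|\rho^{-1/2}u\|+\|\rho^{1/2}\nabla u\| .
$$
From now on, derivatives are understood in the sense of distributions
on $X^\circ$. Supports are taken in $X$ and may contain singular
points.

\begin{proposition}\label{est}
Let $Q\subset X$ be compact. If $u\in L^2$ is supported in $Q$ and
$\rho^{1/2}Du\in L^2$, then
\begin{equation}\label{est1}
 \|u\|_1\le C_Q\bigl(\|\rho^{1/2}Du\|+\|u\|\bigr).
\end{equation}
\end{proposition}

We shall use the following simple facts. Let
$$
 \cE=\{u:\ \rho^{-1/2}u\in L^2,\ \rho^{1/2}Du\in L^2\}.
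$$
A compactly supported element of $\cE$ is a limit in $\cE$ of spinors
in $C_c^\infty(X^\circ)$ with nearly the same support. To see this,
multiply it by a cutoff function of $\rho/\eps$, whose differential is
$O(\rho^{-1})$, and mollify. On the product of a Euclidean space and a
cone, the same holds for all elements of $\cE$, since one can also cut
off at infinity. For such elements, it follows that
\begin{equation}\label{green}
 (Du,u')=(u,Du').
\end{equation}

\begin{proof}[Proof of Proposition~\ref{est}]
By a partition of unity, the assertion is local. Near a regular point
it is the usual elliptic estimate. So let $Q$ be a small neighborhood
of a singular point with data $H$, $W$, $B$, and $\cC$. By induction,
we may assume that the proposition holds for all Hamiltonian manifolds
near all points whose stabilizers have dimension less than $\dim H$.

\paragraph{A. Estimate for the flat model.}
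Let $D_N$ be the Dirac operator on $N=V^H\times\cC$, where $V^H$
carries the constant structure found at $y=0$. We claim that
\begin{equation}\label{flat}
 \|u\|_1\le C\|\rho^{1/2}D_Nu\|,\qquad u\in\cE(N).
\end{equation}

The inductive assumption applies on $\{|y|\le2,\ 1/4\le r\le4\}$. The
dilations of $N$ and the translations in $y$ move this set around
$\{r>0\}$, and there is a subordinate partition of unity of bounded
multiplicity whose differentials are $O(r^{-1})$. Summing the squares
of the rescaled estimates and using $\rho\le r$, we get
\begin{equation}\label{flat1}
 \|u\|_1\le C\bigl(\|\rho^{1/2}D_Nu\|+\|r^{-1/2}u\|\bigr)
\end{equation}
for every $u$ such that the right-hand side is finite.

Next, consider $T=r^{1/2}D_Nr^{1/2}$. Up to conjugation, this is the
Dirac operator of the metric $r^{-2}g$, which is the product of a
hyperbolic metric and that of the link. (This conformal change is
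familiar from surgery theory; e.g., see~\cite{ADH}.) Let $D_y$ be the
Dirac operator along $V^H$. By \eqref{cone},
$$
 T=T_1+cA,\qquad T_1=rD_y+c\bigl(r\partial_r+\tfrac12\bigr).
$$
The operators $T_1$ and $cA$ are symmetric and anticommute. Hence
Proposition~\ref{gap} gives
$$
 \|Tv\|^2=\|T_1v\|^2+\|Av\|^2\ge\tfrac14\|v\|^2,\qquad
 v\in C_c^\infty(N^\circ).
$$
If $v$ and $Tv$ lie in $L^2$, then $r^{1/2}v\in\cE(N)$ by
\eqref{flat1}. By \eqref{green}, the maximal extension of $T$ is
therefore symmetric. So $T$ is essentially self-adjoint, and its
closure has an inverse of norm at most $2$.

Given $h\in L^2$, set $u'=r^{1/2}T^{-1}h$. Then $D_Nu'=r^{-1/2}h$, and
$\|u'\|_1\le C\|h\|$ by \eqref{flat1}. For $u\in\cE(N)$, we obtain
$$
 |(r^{-1/2}u,h)|=|(u,D_Nu')|=|(D_Nu,u')|
 \le C\|\rho^{1/2}D_Nu\|\,\|h\| .
$$
Thus $\|r^{-1/2}u\|\le C\|\rho^{1/2}D_Nu\|$. Together with
\eqref{flat1}, this proves \eqref{flat}.

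\paragraph{B. Freezing the coefficients.}
Let $D_0$ be the product operator in Lemma~\ref{compare}. The operator
$D_0-D_N$ has smooth coefficients depending only on $y$, and its
principal part vanishes at $y=0$. Combining this with \eqref{comp1},
we find that
$$
 \|\rho^{1/2}(D-D_N)u\|+\|\rho^{1/2}(D_0-D_N)u\|\le C\eta\|u\|_1
$$
for $u$ supported in $U=\{|y|<\eta,\ r<\eta\}$. Fix a small $\eta$.
Then \eqref{flat} implies that
\begin{equation}\label{frozen}
 \|u\|_1\le C\|\rho^{1/2}Du\|,\qquad
 \|u\|_1\le C\|\rho^{1/2}D_0u\|
\end{equation}
for $u\in C_c^\infty(U^\circ)$. By density, each of these estimates
holds whenever $u$ has compact support in $U$, $\rho^{-1/2}u\in L^2$,
and the right-hand side is finite.

We take $Q\subset U$. It remains to prove that the spinor $u$ in the
proposition satisfies $\rho^{-1/2}u\in L^2$.

\paragraph{C. Essential self-adjointness of $D_0$.}
Suppose that $\phi$ and $A\phi$ lie in $L^2(\Omega)$. The inductive
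assumption for $(W\setminus0)\red H$, applied to $f(r)\phi$ with a
test function $f$, gives
$$
 \|\rho^{-1/2}\phi\|\le C\bigl(\|A\phi\|+\|\phi\|\bigr).
$$
As in \eqref{green}, it follows that $A$ is essentially self-adjoint.
The same estimate and the Rellich lemma on the sets $\{\rho\ge\eps\}$
show that its resolvent is compact. By Proposition~\ref{gap},
$L^2(\Omega)$ has an orthonormal basis consisting of pairs
$\phi,c\phi$ with $A\phi=\lambda\phi$ and $\lambda\ge\frac12$.

Let $v\in L^2$ satisfy $D_\cC v=\pm iv$. Its component
$a(r)\phi+b(r)c\phi$ satisfies
$$
 a'+\frac\lambda r\,a=\pm ib,\qquad
 -a''+\frac{\lambda(\lambda+1)}{r^2}\,a+a=0 .
$$
The only solution of the second equation that does not grow
exponentially is, up to a factor, $r^{1/2}K_{\lambda+1/2}(r)$. It
behaves like $r^{-\lambda}$ at zero and is not square integrable.
Hence $v=0$, and $D_\cC$ is essentially self-adjoint.

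Extend the almost Hermitian structure from a neighborhood of $0\in B$
to all of $V^H$, so that it is constant outside a compact set. We may
assume that this neighborhood contains $\{|y|\le\eta\}$. Then $D_0$
becomes the graded tensor sum of two essentially self-adjoint
operators. So it is essentially self-adjoint on $N^\circ$.

\paragraph{D. Regularity.}
Let $\theta$ be a smooth function equal to $0$ near zero and to $1$
near infinity, and set $\chi_\eps=r^{1/2}\theta(r/\eps)$. The
inductive assumption gives $\chi_\eps u\in\cE$. Since
$\rho^{1/2}|d\chi_\eps|\le C$, the first estimate in \eqref{frozen}
bounds $\|\chi_\eps u\|_1$ uniformly in $\eps$. Consequently,
$$
 r^{1/2}\rho^{-1/2}u\in L^2,\qquad r^{1/2}\rho^{1/2}\nabla u\in L^2 .
$$
The factor $r$ in \eqref{comp1} now shows that $f=(D_0-i)u$ satisfies
$\rho^{1/2}f\in L^2$.

Let $\chi$ be a smooth function of $(y,r)$ with compact support in $U$
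that is equal to $1$ near $Q$. Let $R_\pm=(D_0\mp i)^{-1}$. By step~C
and \eqref{frozen}, we have $\|\chi R_\pm h\|_1\le C\|h\|$. Since
$R_+^*=R_-$, it follows by duality that
$$
 \|R_+h\|\le C\|\rho^{1/2}h\|
$$
for $h\in L^2$ supported in $\{\chi=1\}$. Choose $f_n\in L^2$
supported in $Q$ with $\rho^{1/2}f_n\to\rho^{1/2}f$ in $L^2$, and set
$u_n=R_+f_n$. Then $u_n$ converges in $L^2$ to some $u'$. Since
$$
 D_0(\chi u_n)=f_n+i\chi u_n+c(d\chi)u_n ,
$$
the second estimate in \eqref{frozen} bounds $\|\chi u_n\|_1$
uniformly in $n$. Hence $\rho^{-1/2}\chi u'\in L^2$. Finally,
$(D_0-i)(u-u')=0$ and $u-u'\in L^2$, so $u=u'$ by step~C. Thus
$u=\chi u'$ and $\rho^{-1/2}u\in L^2$, as required.
\end{proof}

\paragraph{3. Classes in analytic $K$-homology.}

\begin{proposition}\label{class}
Let $Z$ be compact. For every adapted structure and every admissible
bundle $E$, the operator $D_X^E$ is essentially self-adjoint on
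$C_c^\infty(X^\circ)$ and has compact resolvent. It defines a class
$$
 [D_X^E]\in K^0(C(X))=K_0(X).
$$
This class does not depend on the metric and the connection of $E$ and
is constant along smooth paths of adapted structures. In particular,
it is the same for all invariant $J$ compatible with $\omega$.
\end{proposition}

\begin{proof}
By Proposition~\ref{est}, the maximal domain of $D$ is contained in
$\cE$. By \eqref{green}, the maximal extension is symmetric, so $D$ is
essentially self-adjoint. The embedding $\cE\subset L^2$ is compact,
because $\|u\|_{L^2(\rho<\eps)}\le\eps^{1/2}\|u\|_1$ and the Rellich
lemma applies on $\{\rho\ge\eps\}$. Smooth invariant functions on $M$
give a dense subalgebra of $C(X)$. They preserve the domain and have
bounded commutators with $D$. Hence the bounded transform
$D(1+D^2)^{-1/2}$ is a Fredholm module over $C(X)$~\cite{BJ}.

A bounded odd symmetric perturbation of $D$ changes the bounded
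transform by a compact operator. This takes care of the connection of
$E$, and a change of its metric reduces to a change of the connection.

Now consider a path $D_t$. By Proposition~\ref{est} and
Lemma~\ref{compare}, the space $\cE=\{u:\|u\|_1<\infty\}$ does not
depend on $t$, and
$$
 D_t-i\colon\cE\longrightarrow\rho^{-1/2}L^2
$$
is norm continuous in $t$. This operator is invertible. Indeed,
\eqref{green} gives
$\|u\|^2\le\|\rho^{1/2}(D_t-i)u\|\,\|u\|_1$. So the operator is
bounded below by \eqref{est1}, and its range contains the dense
subspace $L^2$. Thus the resolvents are norm continuous in $L^2$. So
are the commutators with smooth invariant functions. The family $D_t$
therefore defines a Kasparov module over $C[0,1]$, which is the
desired homotopy.
\end{proof}

\begin{remark}
One can replace $X^\circ$ by the principal orbit type stratum, which
is a smooth manifold. Its complement in $X^\circ$ is a locally finite
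union of symplectic suborbifolds of codimension at least two. Sections
vanishing near such a set are dense in $H^1$, so the closure of $D$
and its $L^2$-kernel do not change.
\end{remark}

\section{Quantization commutes with reduction}

\paragraph{1. Main theorem.}

\begin{theorem}\label{main}
Let $M$ be a Hamiltonian $G$-manifold with compact zero level, let $J$
be an invariant compatible almost complex structure, and let $E$ be an
admissible bundle. Then
\begin{equation}\label{main1}
 [D_X^E]=\pi_*[D_{\widetilde X}^{\widetilde E}]\in K_0(X).
\end{equation}
If $M$ is closed and connected and $L$ is an equivariant prequantum
line bundle, then the space of $L^2$-solutions of $D_X^Lu=0$ on
$X^\circ$ is finite-dimensional, and
\begin{equation}\label{main2}
 (\ind D_M^L)^G=\dim\ker_{L^2}D_X^{L,+}-\dim\ker_{L^2}D_X^{L,-}.
\end{equation}
\end{theorem}

\begin{proof}
0. By Proposition~\ref{class}, the right-hand side of \eqref{main2} is
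finite and is the image of $[D_X^L]$ in the $K$-homology of a point.
So \eqref{main2} follows from \eqref{main1} and Theorem~\ref{ms}. It
suffices to prove \eqref{main1} for a single blow-up
$\pi\colon X'\to X$ along a closed stratum $S$. We use the notation of
Section~\ref{geom} and omit the coefficient bundles.

Replace $W$ by $\ov W$ and by $\ov W{}'$ in $Y$. This gives two more
Hamiltonian manifolds with compact zero levels. Their quotients are
orbibundles
$$
 p\colon\ov X=P\times_K\ov\cC\longrightarrow S,\qquad
 p'\colon\ov X{}'=P\times_K\ov\cC{}'\longrightarrow S
$$
with fibers $\ov\cC=\ov W\red H$ and $\ov\cC{}'=\ov W{}'\red H$. On
both we use the pullback of $E_S$. We regard $p$ and $p'$ as maps to
$X$ via the inclusion $S\subset X$.

1. We first prove the excision formula
\begin{equation}\label{excision}
 [D_X]+p'_*[D_{\ov X{}'}]=\pi_*[D_{X'}]+p_*[D_{\ov X}]\in K_0(X)
\end{equation}
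by the standard cutting and pasting argument (cf.~\cite{Bu}). Let
$\eps<a<b<\delta$. The four spaces have the open covers
\begin{align*}
 X&=X_{r<b}\cup X_{r>a}, & X'&=X'_{r<b}\cup X_{r>a},\\
 \ov X&=X_{r<b}\cup\ov X_{r>a}, &
 \ov X{}'&=X'_{r<b}\cup\ov X_{r>a},
\end{align*}
where $r=|w|$, and $X_{r>a}$ includes the part of $X$ outside $Y$. By
Proposition~\ref{class}, we may choose the almost complex structures
and the connections so that they agree on the common pieces.

Let $h\colon X\to X$ be given by $w\mapsto\lambda(|w|)w$, where
$0\le\lambda\le1$, $\lambda=0$ on $[0,b]$, and $\lambda=1$ on
$[\delta,\infty)$. This map is homotopic to the identity. The same
formula defines the blow-down map $\pi$. The maps $h$, $\pi$, $p$, and
$p'$ agree on the common pieces.

Take smooth real functions $\varphi(r)$ and $\psi(r)$ supported in
$\{r<b\}$ and $\{r>a\}$, respectively, with $\varphi^2+\psi^2=1$. The
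operator
$$
 L^2(X)\oplus L^2(\ov X{}')\longrightarrow L^2(X')\oplus L^2(\ov X),
 \qquad (u,v)\longmapsto(\psi u+\varphi v,\ \varphi u-\psi v),
$$
is unitary and intertwines the actions of $C(X)$ defined by these four
maps. It preserves compactly supported smooth spinors and intertwines
the Dirac operators up to a bounded operator. This proves
\eqref{excision}. It remains to show that
\begin{equation}\label{fibered}
 p_*[D_{\ov X}]=p'_*[D_{\ov X{}'}]\in K_0(S).
\end{equation}

2. Let us deform the structure on $\ov X$ to one of product type.
Replace $\nu$ by $t\nu$ in \eqref{coupling}, where $0\le t\le1$. If
$\delta$ is small, this gives nondegenerate two-forms $\omega_t$ near
the zero level. They have the same contractions with the generators of
$G$, since the orbits of $G$ are vertical.

On the vertical spaces, use the $(G\times K)$-invariant compatible
structure on $F(\ov W)$ obtained by reduction from the K\"ahler
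structure of $\ov W$ and a bi-invariant compatible structure on
$T^*G$. Its reduction by $G$ is the K\"ahler structure of $\ov\cC$. On
the horizontal spaces, use the polar decomposition of $\omega_t$ with
respect to a fixed compatible metric on $S$. We obtain a path of
adapted structures. For $t=1$, the structure is compatible with the
symplectic form. For $t=0$, the horizontal structure is the pullback
of that of $S$. By Proposition~\ref{class}, we may compute the class
of $D_{\ov X}$ at $t=0$.

3. We now use the multiplicativity argument of Atiyah and
Singer~\cite{AS}. The exterior derivative on the regular part of
$P\times_K\ov\cC$ is the sum of the fiberwise derivative, the
horizontal covariant derivative, and the contraction with the
curvature. Projecting onto forms of type $(0,\bullet)$ and adding the
adjoints, we get
$$
 D_{\ov X}=D_v+D_h+R .
$$
Here $D_v$ is $D_{\ov\cC}$ acting along the fibers, and $D_h$ is the
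Dirac operator of $S$ with coefficients in $E_S$ and in the bundle
associated with the $K$-module of spinors on $\ov\cC$. The operator
$R$ has order zero and is linear in the vector fields of $K$ on
$\ov\cC$. These fields are bounded, and so is $R$. The operators $D_h$
and $D_v$ anticommute, because $K$ commutes with $D_{\ov\cC}$.

By Proposition~\ref{class}, applied to $\ov W$, the operator
$D_{\ov\cC}^2$ has discrete spectrum. Its eigenspaces are
finite-dimensional $K$-modules. They split $D_h+D_v$ into a direct sum
of elliptic operators on the compact orbifold $S$. This direct sum is
self-adjoint and extends the operator on compactly supported spinors,
so it is the closure of the latter.

On the sum of the parts with nonzero eigenvalues, $D_v|D_v|^{-1}$ is
an odd involution. It commutes with $C(S)$ and with $(D_h+D_v)^2$, and
its anticommutator with $D_h+D_v$ is nonnegative. Hence this part is
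homotopic to a degenerate Fredholm module (see~\cite{HR}), and
\begin{equation}\label{mult}
 p_*[D_{\ov X}]=\bigl[D_S^{\,E_S\otimes(P\times_K\cN)}\bigr],\qquad
 \cN=\ker_{L^2}D_{\ov\cC}.
\end{equation}
The same argument applies to $\ov X{}'$, with $\cN$ replaced by
$\cN'=\ker_{L^2}D_{\ov\cC{}'}$.

4. It remains to compare the two kernels.

\begin{lemma}\label{kernels}
The graded $K$-modules $\cN$ and $\cN'$ are isomorphic.
\end{lemma}

\begin{proof}
Let $\Sigma=\Omega/S^1$. This is the regular part of the K\"ahler
quotient $\mathbb P(W)\red H$, and its complex dimension is $k-1$. We
show that both modules are isomorphic to the space of closed square
integrable $(0,\bullet)$-forms on $\Sigma$.

Let $\mathcal F$ be the regular part of $\ov\cC$ or of $\ov\cC{}'$.
The complement of the fixed points of the scalar circle action in
$\ov W$ or $\ov W{}'$ is $U(W)$-equivariantly biholomorphic to
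$W\setminus0$, and the moment map of $H$ is a positive multiple of
$\mu_W$ there. For $w\in Z_W$, the space $\fh w$ is orthogonal to
$\mathbb Cw$. In particular, the stabilizers of $w$ and of the line
$\mathbb Cw$ have the same Lie algebra. It follows that $\mathcal F$
is obtained from the complex orbifold $\cC^\circ$ by adding a copy of
$\Sigma$ at infinity and, in the case of $\ov\cC{}'$, another copy at
the origin. Thus $\mathcal F$ fibers holomorphically over $\Sigma$.
The fibers are connected and have finite area, and the metric on their
orthogonal complement is a bounded function of $r$ times the metric of
$\Sigma$. The generator $\kappa$ of the circle action is bounded and
vanishes on the added copies of $\Sigma$.

Let $u$ be an $L^2$-solution of $Du=0$ on $\mathcal F$. By
Proposition~\ref{class}, there are compactly supported $u_n\to u$ with
$Du_n\to0$. By \eqref{kahler}, the forms $\db u_n$, $\partial u_n$,
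and $d^*u_n=\db^{\,*}u_n$ tend to zero. So $du=0$, and we may assume
that $u$ has pure degree. Since the kernel is finite-dimensional, we
may also assume that $\mathcal L_\kappa u=imu$ for some integer $m$.
Then
$$
 im\|u\|^2=\lim\,(d\iota_\kappa u,u_n)
 =\lim\,(\iota_\kappa u,d^*u_n)=0 .
$$
Hence $\mathcal L_\kappa u=0$, and the form $v=\iota_\kappa u$ is
closed. Since $u$ has type $(0,q)$, the contraction of $v$ with
$J\kappa$ vanishes together with its contraction with $\kappa$.
Therefore $v$ is the pullback of a form on $\Sigma$. But $v$ vanishes
along the section at infinity, so $v=0$. The same reasoning now shows
that $u$ is the pullback of a closed $(0,q)$-form $\beta$ on $\Sigma$.
Since $q\le k-1$, the description of the metric shows that $u\in L^2$
if and only if $\beta\in L^2$.

Conversely, the pullback $u$ of such a form is closed and has type
$(0,q)$. So $\db u=0$ and $\partial u=0$, and the K\"ahler identities
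give $\db^{\,*}u=0$. All these identifications commute with $K$.
\end{proof}

5. Formula \eqref{mult} and Lemma~\ref{kernels} give \eqref{fibered}.
By \eqref{excision}, $[D_X]=\pi_*[D_{X'}]$, and the theorem follows.
\end{proof}

\begin{remark}
Formula \eqref{main2} determines the whole character of $\ind D_M^L$.
Let $\mathcal O_\lambda^-$ be the coadjoint orbit of a dominant weight
$\lambda$, with the opposite symplectic form. By the Borel--Weil
theorem and \eqref{main2} for $M\times\mathcal O_\lambda^-$, the
multiplicity of the representation with highest weight $\lambda$ is
the $L^2$-index of the Dirac operator on the smooth part of
$\mu^{-1}(\mathcal O_\lambda)/G$. This holds for every $\lambda$,
whether or not it is a regular value.
\end{remark}

\paragraph{2. Obstruction, Todd class, and the Poincar\'e mapping.}
Let $M$ be closed and connected, and let $Z$ be nonempty. The Dirac
operator on the smooth part always defines a class
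$[D_{X^\circ}]\in K^0(C_0(X^\circ))$. The obstruction considered
in~\cite{NSS,NSS2} is its image under the boundary mapping
$$
 \partial\colon K^0(C_0(X^\circ))\longrightarrow
 K^1(C(X\setminus X^\circ)).
$$
Define the \emph{Todd class} and the \emph{Poincar\'e mapping} of the
singular quotient by
$$
 \Td(X)=\ch[D_X]\in H_*(X;\mathbb Q),\qquad
 \tau_X\colon K^*(X)\longrightarrow K_*(X),\quad
 x\longmapsto x\cap[D_X].
$$

\begin{proposition}
The following assertions hold.
\begin{enumerate}
\item The obstruction $\partial[D_{X^\circ}]$ is zero.
\item If the stabilizers of the points of $Z$ act trivially on $L$, so
that $L$ descends to a line bundle $L_X$ on $X$, then
$$
 (\ind D_M^L)^G=\bigl\langle e^{c_1(L_X)},\Td(X)\bigr\rangle .
$$
\item If $X$ is a rational homology manifold, then
$\tau_X\otimes\mathbb Q$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
The class $[D_X]$ restricts to $[D_{X^\circ}]$, so the first assertion
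follows from the exact sequence of the pair.

Under the assumption of the second assertion, $L$ is isomorphic near
$Z$ to the range of a smooth invariant matrix projection. The
compression of $D_X$ by this projection differs from $D_X^L$ by a
bounded operator. Hence $[D_X^L]=[L_X]\cap[D_X]$, and it remains to
apply the Chern character and \eqref{main2}.

Finally, the Chern character turns $\tau_X$ into the cap product with
$\Td(X)$. The restriction of $[D_X]$ to the principal stratum is the
usual Dirac class of a manifold. So the top component of $\Td(X)$ is
the fundamental class. The cap product with $\Td(X)$ is thus
triangular with respect to the degree, with the Poincar\'e duality
mappings of $X$ on the diagonal. These are isomorphisms if $X$ is a
rational homology manifold.
\end{proof}

\end{document}
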